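\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\Res{\operatorname{Res}}
\def\Lie{\operatorname{Lie}}
\def\Ad{\operatorname{Ad}}
\def\Aut{\operatorname{Aut}}
\def\Pic{\operatorname{Pic}}
\def\GL{\operatorname{GL}}
\def\Sp{\operatorname{Sp}}
\def\Nrd{\operatorname{Nrd}}
\def\st{\operatorname{st}}
\def\rad{\operatorname{rad}}
\def\red{\mathrm{red}}
\def\Ga{\mathbb G_a}
\def\Gm{\mathbb G_m}

\begin{document}

\title{Torsors and the orbit problem in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

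\begin{abstract}
It is shown that one can decide whether a torsor under an affine group scheme of finite type over a global function field has an $S$-integral point.
The group need not be smooth, connected or reductive, and no characteristic is excluded.
It follows that the orbit problem is decidable for $S$-arithmetic congruence groups over global function fields.
This is the positive characteristic counterpart of the theorem of Grunewald and Segal.
In particular, conjugacy in these groups, equivalence of forms over $\mathbb F_q[t]$, and isomorphism of finite $\mathbb F_q[t]$-algebras are decidable.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent
The orbit problem for an arithmetic group $\Gamma$, acting algebraically on a variety, asks for an algorithm that decides whether two rational points lie in the same $\Gamma$-orbit.
It includes conjugacy of integral matrices, equivalence of integral forms, and isomorphism of algebras of finite rank.
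Conjugacy in $\GL_n(\mathbb Z)$ was settled by Grunewald~\cite{grunewald} and Sarkisyan~\cite{sarkisyan}.
The general problem was solved by Grunewald and Segal, first over $\mathbb Z$ in~\cite{gs1} and then for $S$-arithmetic groups over number fields in~\cite{gs2}.
Much less has been known over global function fields.
Grunewald and Iyudu~\cite{gi} solved the conjugacy problem for $2\times2$ matrices over $\mathbb F_q[t]$, and to our knowledge the general orbit problem has remained open.
We solve it here, for the groups $G(\mathcal O_S)$ and their congruence subgroups, where $G$ is any affine group scheme of finite type.

There are several obstacles to transporting the characteristic zero arguments.
Arithmetic groups need not be finitely generated; Nagao~\cite{nagao} showed that $\GL_2(\mathbb F_q[t])$ is not.
The image of an arithmetic group under a surjective homomorphism need not be arithmetic, as one sees from $x\mapsto x^p-x$.
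And even when the acting group is $\GL_n$, stabilisers may be non-reduced, their unipotent radicals may not be defined over the ground field, and their unipotent subgroups may contain no copy of~$\Ga$.
Conrad~\cite{conrad} overcame difficulties of this last kind in proving the finiteness of class numbers, using the theory of pseudo-reductive groups of~\cite{cgp}.
Brauer--Manin obstructions for homogeneous spaces have since been studied by Rosengarten~\cite{rosengarten}, Demarche and Harari~\cite{dh}, and \DJ onlagi\'c~\cite{donlagic}, under pseudo-reductivity, reductivity or commutativity hypotheses.
These works are not concerned with algorithms.

The elements of $G$ that carry one point to another form a torsor under a stabiliser, if there are any.
Our main result is that the existence of an $S$-integral point is decidable for every torsor under an affine group scheme of finite type, in any affine embedding.
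This is Theorem~\ref{main} below, and the orbit problem is Corollary~\ref{orbit}.
For arbitrary affine varieties the same question is undecidable, by Denef~\cite{denef}.

The algorithm does not compute the structure of the group, and does not even need to be told the group.
In Section~\ref{section-axioms} we list some first-order properties of $\mathbb F_p[t]$, expressing that polynomials have degrees and residues, that class groups are finite, and that unit groups are finitely generated.
Given the equations of a torsor, one searches at the same time for a solution and for a proof from these axioms that there is none.
To see that the search ends, we must show that a solution in any model of the axioms yields a solution in $\mathbb F_p[t]$.
This is the content of Theorem~\ref{approx}.
Its proof is free to use structure theory non-effectively.
The price is that we obtain no useful bound on the running time.

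Nonstandard points were used in diophantine geometry by Robinson and Roquette~\cite{rr}, and our d\'evissage in Section~\ref{section-approx} draws on the same structure theory as that of~\cite{conrad}.
We need one further fact about groups: over a global function field, the simply connected pseudo-semisimple groups have no perfect central extensions by nontrivial unipotent groups.
It is proved in Section~\ref{section-sc}, after the results we quote have been collected in Section~\ref{section-groups}.
The applications are in Section~\ref{section-decide}, where we also explain why arbitrary finite index subgroups, presented as in~\cite{gs1}, cannot be allowed in positive characteristic.

\bigskip
\section{Affine groups in characteristic $p$}
\label{section-groups}

\noindent
Throughout, $R=\mathbb F_p[t]$, $K=\mathbb F_p(t)$ and $K_\infty=\mathbb F_p((1/t))$.
We write $\widehat R$ for the profinite completion of $R$ and $\mathbb A=K\otimes_R\widehat R$ for the ring of finite adeles.
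Other global function fields will be reached by Weil restriction, denoted $\Res$.

A {\em group} over a field $k$ is an affine group scheme of finite type.
A {\em torsor} under $H$ is a nonempty affine $k$-scheme $X$ of finite type with a right action of $H$ for which $X\times H\to X\times X$ is an isomorphism.
Let $k_s\subseteq\bar k$ be separable and algebraic closures.
The Zariski closure of $H(k_s)$ is a smooth $k$-subgroup \cite[C.4.1]{cgp}, and we denote its identity component by $H^\circ$.

If $H$ is smooth and connected then $\rad_u(H)$ is its largest smooth connected normal unipotent $k$-subgroup, and $H$ is {\em pseudo-reductive} if $\rad_u(H)=1$.
We set $H^{\red}:=H_{\bar k}/\rad_u(H_{\bar k})$.
A smooth connected unipotent group is {\em split} if it is an iterated extension of copies of $\Ga$, and {\em wound} if it admits no nonconstant map from the affine line.
The following is due to Tits; see \cite[B.1.7, B.1.13, B.3.2--B.3.4, B.4.4]{cgp}.

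\begin{fact}
\label{wound}
Let $U$ be a smooth connected unipotent $K$-group.
\begin{itemize}
\item[(a)] There is a unique split normal subgroup $U_{\rm sp}$ with $U/U_{\rm sp}$ wound. Its formation commutes with separable field extension.
\item[(b)] If $U$ is wound then every action of a torus on $U$ by automorphisms is trivial.
\item[(c)] If $U\neq1$ is wound then it has a nontrivial quotient that is the kernel of a homomorphism $f:\Ga^n\to\Ga$ of the form
$$f(x)=\sum_{j=1}^n\big(c_jx_j^{q_j}+\text{terms of lower degree in }x_j\big),$$
where the $q_j$ are powers of $p$ and $\sum_jc_jx_j^{q_j}$ has no nontrivial zero in $K^n$.
\end{itemize}
\end{fact}

By~(a), if $U$ is normal in a smooth group then so is $U_{\rm sp}$.

Now suppose $[k:k^p]=p$, as is the case for finite extensions of $K$ and of $K_s$.
Call a $k$-group {\em basic} if it is of one of three kinds: semisimple, absolutely simple and simply connected; basic exotic; or basic non-reduced.
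The last two kinds occur only for $p\leq3$.
They are constructed in Chapters~7 and~9 of~\cite{cgp}, and what we need about them is in Fact~\ref{basic}.
Basic groups stay basic under separable algebraic field extension.
We call a finite product $\prod_i\Res_{k_i/k}G_i$, with each $k_i/k$ finite and $G_i$ basic over $k_i$, a {\em basic product}.

\begin{fact}[Theorems~5.1.1 and~10.2.1 of~\cite{cgp}]
\label{classification}
Suppose $[k:k^p]=p$.
Every perfect pseudo-reductive $k$-group is the quotient of a basic product by a central subgroup scheme.
\end{fact}

\begin{fact}
\label{basic}
Suppose $[k:k^p]=p$ and $G$ is basic over $k$.
Put $k'=k$ if $G$ is semisimple and $k'=k^{1/p}$ otherwise.
Then $G':=G_{k'}/\rad_u(G_{k'})$ is semisimple, absolutely simple and simply connected.
Let $\xi:G\to\Res_{k'/k}G'$ be the natural map.
\begin{itemize}
\item[(a)] The scheme-theoretic kernel of $\xi$ meets every Cartan subgroup trivially.
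\item[(b)] Suppose $k=k_s$, and let $C$ be the centraliser of a maximal torus $T$ of $G$.
For a simple root $a$ of $G'$, put $k_a=k$ if $G$ is exotic and $a$ is long, and $k_a=k'$ otherwise.
There is a pinning of $G'$ relative to the image of $T$, with root homomorphisms $x_{\pm a}$ and root vectors $e_{\pm a}$, such that
$$\xi(C)\subseteq\prod_a a^\vee(\Res_{k_a/k}\Gm),\qquad x_{-a}(k_a)\subseteq\xi(G(k)),\qquad e_a\in d\xi(\Lie G).$$
\item[(c)] If $G$ is not semisimple then there is a homomorphism $G\to\overline G$ that is bijective on $k$-points and on $H^1(k,\cdot)$, and is a homeomorphism on adelic points if $k$ is global.
In the exotic case $\overline G$ is semisimple, absolutely simple, simply connected, and not of type $A$.
In the non-reduced case $G'=\Sp_{2n}$ and the homomorphism is $\xi$.
\end{itemize}
\end{fact}

Part~(c) is \cite[7.3.3, 9.9.4]{cgp}; see also \cite[\S2.3]{conrad}.
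An exotic group is constructed as a subgroup of $\Res_{k'/k}G'$, and (a) and~(b) record its Cartan subgroups and root groups \cite[\S\S7.1--7.2]{cgp}.
For a non-reduced group, (a) says that it is of minimal type \cite[\S\S9.8--9.9]{cgp}, and (b) follows from~(c) on taking the pinning from a Levi subgroup \cite[3.4.6]{cgp}.

Let us say that a smooth connected $K$-group $N$ is {\em flexible} if $H^1(K,N)=1$ and $N(K)$ is dense in $N(\mathbb A)$.
Split unipotent groups are flexible, and so are products of flexible groups.

\begin{fact}
\label{arithmetic}
Suppose $L/K$ is finite and $G$ is basic over $L$.
Then one of the following holds.
\begin{itemize}
\item[(a)] $\Res_{L/K}G$ is flexible.
\item[(b)] $G$ is semisimple, and over some finite extension $L'/L$ its adjoint group is $\Aut(D)$, where $D\neq L'$ is a central simple $L'$-algebra that remains a division algebra at every place above $\infty$.
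\end{itemize}
\end{fact}

\begin{proof}
We have $H^1(K,\Res_{L/K}G)=H^1(L,G)$.
Suppose $G$ is semisimple.
Then $H^1(L,G)=1$ by Harder~\cite{harder}.
If $G$ is isotropic at some place above $\infty$, then (a) holds by the strong approximation theorem of Margulis and Prasad~\cite{margulis,prasad}.
Otherwise, by Bruhat and Tits~\cite{bt}, at each such place $G$ is the norm one group of a central division algebra.
So $G$ is of type $A$, and it becomes an inner form over an extension $L'$ of degree at most two in which all these places split.
This gives~(b).
If $G$ is not semisimple then Fact~\ref{basic}(c) and what we have just said give~(a).
\end{proof}

\bigskip
\section{Groups of simply connected type}
\label{section-sc}

\noindent
Fact~\ref{classification} describes a subquotient of a given group, whereas we will need an actual subgroup.
The point is to show that certain central extensions are trivial.
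A splitting criterion of a similar kind is \cite[5.1.3]{cgp}.
The argument here treats the three kinds of basic group together, and it allows the kernel to be smooth.

\begin{lemma}
\label{lie}
Suppose $k=k_s$, $[k:k^p]=p$, and $P$ is a basic product over $k$.
Then $\Lie P$ is additively generated by the elements $(\Ad g-1)v$ with $g\in P(k)$ and $v\in\Lie P$.
\end{lemma}

\begin{proof}
The statement passes to products and Weil restrictions, so let $P=G$ be basic, and use the notation of Fact~\ref{basic}(b).
These elements generate a $G$-stable subspace $\mathfrak m$, which contains every nonzero weight space of $T$.
It remains to see that $\mathfrak m$ contains the zero weight space $\Lie C$.
Let $h_a=da^\vee(1)$.
For $c\in k_a$, the space $d\xi(\mathfrak m)$ contains
$$(\Ad x_{-a}(c)-1)e_a=\pm ch_a\pm c^2e_{-a}.$$
Taking components of weight zero, we get
$$d\xi(\mathfrak m\cap\Lie C)\supseteq\bigoplus_ak_ah_a\supseteq d\xi(\Lie C).$$
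But $d\xi$ is injective on $\Lie C$ by Fact~\ref{basic}(a).
\end{proof}

\begin{lemma}
\label{schur}
With $k$ and $P$ as above, the abstract group $P(k)$ is perfect, and its central extensions by abelian groups of exponent a power of $p$ all split.
\end{lemma}

\begin{proof}
By Fact~\ref{basic}(c), $P(k)$ is a finite product of simply connected simple Chevalley groups over separably closed fields $l$ with $[l:l^p]=p$.
These are perfect, so it suffices to show that the Schur multiplier of each is $p$-divisible, that is, has no nonzero homomorphism to $\mathbb F_p$.

Note first that $K_2(l)$ is $p$-divisible.
Indeed, if $\mathrm N$ is the transfer from $l^{1/p}$ to $l$, then the projection formula gives
$\{a,b\}=\mathrm N\{a,b^{1/p}\}=p\,\mathrm N\{a^{1/p},b^{1/p}\}$.

The multiplier is generated by Steinberg's symbols, indexed by pairs $a,b\in l^\times$.
Let $c(a,b)$ be their images under a homomorphism to $\mathbb F_p$.
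By \cite[\S\S6--7]{steinberg} and \cite[\S5]{matsumoto} we have, in every type,
\begin{gather*}
c(a,1)=0,\qquad c(a,b)=c(b^{-1},a)=c(a,-ab),\\
c(a,b)=c(a,(1-a)b)\ \text{ if }a\neq1,\qquad c(a,b^2d)=c(a,b^2)+c(a,d),
\end{gather*}
and $(a,b)\mapsto c(a,b^2)$ is bimultiplicative.
This last map kills the pairs $(a,1-a)$, so it factors through $K_2(l)$ and is therefore zero.
Hence $c(a,b)$ depends only on the classes of $a$ and $b$ modulo squares, and vanishes if either is a square.
If $p$ is odd then every element of $l$ is a square, and we are done.

If $p=2$ and $a$ is not a square, write $b=x^2+ay^2$.
If $y=0$ then $b$ is a square.
If $x=0$ then $c(a,b)=c(a,-a)=0$.
Otherwise $c(a,b)=c(a',1-a')=0$, where $a'=ay^2/x^2$.
\end{proof}

\begin{proposition}
\label{central}
Suppose $P$ is a basic product over $K$, $N$ is a perfect smooth connected $K$-group, and $\pi:N\to P$ is a surjective homomorphism whose kernel $Z$ is central and unipotent.
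Then $\pi$ is an isomorphism.
\end{proposition}

\begin{proof}
We may extend scalars to $k=K_s$.
Since $Z$ is central, the commutator map of $N$ factors through a morphism $\kappa:P\times P\to N$.
In particular $\pi(N(k))$ contains all commutators of $P(k)$, and so equals $P(k)$ by Lemma~\ref{schur}.
The same lemma then gives a section $\sigma:P(k)\to N(k)$ that is a homomorphism of abstract groups.
Define
$$\mu:P^{2r}\to N,\qquad \mu(g_1,h_1,\dots,g_r,h_r)=\kappa(g_1,h_1)\cdots\kappa(g_r,h_r).$$
On $k$-points we have $\kappa(g,h)=[\sigma g,\sigma h]=\sigma[g,h]$, and hence $\mu=\sigma\pi\mu$.

For large $r$ the map $\mu$ is dominant, because $N$ is perfect.
The differential of $\pi\mu$ at $(g_1,1,\dots,g_r,1)$ has image containing $\sum_i(\Ad g_i-1)\Lie P$.
So by Lemma~\ref{lie}, for large $r$ the map $\pi\mu$ is smooth on a dense open set $W\subseteq P^{2r}$.
Let $P_0\subseteq P$ be the open image of $W$.

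The scheme $W\times_{P_0}W$ is smooth over $k$, so its $k$-points are schematically dense.
The two maps from it to $N$ induced by $\mu$ agree on $k$-points, and are therefore equal.
By descent, $\mu|_W$ factors through a morphism $P_0\to N$.
This is a section of $\pi$ over $P_0$, hence a closed immersion into $\pi^{-1}(P_0)$, and it has dense image.
As $N$ is reduced, $\pi$ is an isomorphism over $P_0$.
So $Z=1$.
\end{proof}

\begin{definition}[Simply connected type]
A smooth connected group $H$ is {\em of simply connected type} if the derived group of $H^{\red}$ is simply connected.
\end{definition}

\begin{corollary}
\label{perfectpart}
Suppose $H$ is a $K$-group of simply connected type and $U=\rad_u(H)$ is wound.
Then the last term $N$ of the derived series of $H$ is a basic product.
\end{corollary}

\begin{proof}
Being perfect, $N$ is generated by $K$-tori \cite[A.2.11]{cgp}.
So it centralises $U$, by Fact~\ref{wound}(b).
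By Proposition~\ref{central} it is enough to show that the image $P$ of $N$ in $H/U$ is a basic product.

The group $P$ is perfect, and it is pseudo-reductive because it is normal in $H/U$.
The natural map from $P^{\red}$ onto the derived group of $H^{\red}$ is an isomorphism.
Indeed, in $(H/U)_{\bar k}/\rad_u(P_{\bar k})$ the reductive normal subgroup $P^{\red}$ commutes with the unipotent radical.
Their intersection is thus unipotent and central in $P^{\red}$, and so is trivial.
Hence $P^{\red}$ is simply connected.

By Fact~\ref{classification}, $P=\widetilde P/Z$ with $\widetilde P$ a basic product and $Z$ central.
To see that $Z=1$, extend scalars to $k=K_s$ and write $\widetilde P=\prod_i\Res_{k_i/k}G_i$.
The $k_i/k$ are purely inseparable, so $\widetilde P^{\red}=\prod_i(G_i')_{\bar k}$, in the notation of Fact~\ref{basic}.
Its quotient by the image of $Z$ is $P^{\red}$, which is simply connected.
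So that image is trivial.
By adjunction, $Z$ maps trivially to $\prod_i\Res_{k_i'/k}G_i'$.
On the other hand, $Z$ lies in a Cartan subgroup of $\widetilde P$, and this is a product of Weil restrictions of Cartan subgroups of the $G_i$ \cite[A.5.15]{cgp}.
Now Fact~\ref{basic}(a) gives $Z=1$.
\end{proof}

\bigskip
\section{Axioms for $\mathbb F_p[t]$}
\label{section-axioms}

\noindent
We now describe the axioms from which the algorithm reasons.
For a finite extension $L/K$, let $B$ denote the integral closure of $R$ in $L$.
It is a finite free $R$-algebra, and we present it by the multiplication table of a basis.
These tables can be effectively enumerated: they are the ones that define a smooth connected affine curve over $\mathbb F_p$.
Places and Riemann--Roch spaces of $L$ are computable; see for example~\cite{hess}.
We need effective forms of two classical finiteness theorems.

\begin{lemma}
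\label{classical}
Let $B$ be as above.
\begin{itemize}
\item[(a)] One can compute a nonzero $m_B\in R$ such that every ideal $(a,b)$ of $B$ contains an element dividing both $m_Ba$ and $m_Bb$.
\item[(b)] Given $0\neq m\in R$ and $n\geq1$, one can compute a finite set $E_{B,m,n}\subseteq B$ such that every divisor of $m$ in $B$ has the form $eu^n$ with $e\in E_{B,m,n}$ and $u\in B^\times$.
\end{itemize}
\end{lemma}

\begin{proof}
Part~(a) is Hurwitz's argument.
Say $B$ has rank $r$ and structure constants of degree at most $c$.
Let $m_B$ be the product of all monic polynomials of degree at most $rc$.
We may assume $(a,b)\neq0$.
Choose a nonzero $d\in(a,b)$ whose norm has least degree, and let $y\in(a,b)$.
By linear algebra there is a monic $q\in R$ of degree at most $rc$ such that, in each of the $r$ coordinates of $qy/d$, the coefficients of $t^{-1},\dots,t^{-c}$ vanish.
Then $qy/d=\beta+\epsilon$, where $\beta\in B$ and the matrix of multiplication by $\epsilon$ has entries of negative degree.
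The element $\epsilon d=qy-\beta d$ lies in $(a,b)$ and has smaller norm than $d$, so it is zero.
Hence $d$ divides $m_By$.

For~(b), let $w_1,\dots,w_s$ be the places of $L$ above $\infty$.
By the unit theorem, the valuation vectors of units have finite index in
$\Lambda=\{\nu\in\mathbb Z^s:\sum_i\nu_i\deg w_i=0\}$.
By searching through units we find $h\geq1$ such that they contain $h\Lambda$.
Multiplying a divisor of $m$ by the $n$th power of a unit, we can put its valuations at $w_1,\dots,w_{s-1}$ in the interval $[0,nh\deg w_s]$.
Its valuations at the finite places lie between $0$ and those of $m$.
The product formula now bounds its pole at $w_s$.
So it lies in a computable Riemann--Roch space, which we take as $E_{B,m,n}$.
\end{proof}

\begin{definition}[The theory $\mathsf T$]
The language is that of rings, with a constant $t$ and a binary relation written $|a|\leq|b|$.
A model of $\mathsf T$ is an integral domain $\mathcal R$ containing $R$ with the following properties, for all $B$, all nonzero $m\in R$, and all $n\geq1$.
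We write $\mathcal B=\mathcal R\otimes_RB$.
\begin{itemize}
\item[(i)] $\mathcal B$ is an integral domain.
\item[(ii)] Every element of $\mathcal R$ has the form $\sum_{i=0}^{p-1}t^ia_i^p$ with $a_i\in\mathcal R$.
\item[(iii)] The map $R/mR\to\mathcal R/m\mathcal R$ is bijective.
\item[(iv)] The relation is induced by a Krull valuation $|\cdot|$ of the fraction field of $\mathcal R$, written multiplicatively, with $|t|>1$.
If $a\in\mathcal R$ and $|a|\leq1$ then $a\in\mathbb F_p$.
If $|a|\leq|b|$ then $|t(a-cb)|\leq|b|$ for some $c\in\mathbb F_p$.
\item[(v)] Every ideal $(a,b)$ of $\mathcal B$ contains an element dividing $m_Ba$ and $m_Bb$.
\item[(vi)] Every divisor of $m$ in $\mathcal B$ has the form $eu^n$ with $e\in E_{B,m,n}$ and $u\in\mathcal B^\times$.
\end{itemize}
\end{definition}

Elements of $\mathcal B$ are tuples from $\mathcal R$, so these conditions are first-order.
By Lemma~\ref{classical}, the axioms are recursively enumerable, uniformly in $p$, and they hold in $R$ with $|a|=p^{\deg a}$.

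Until the end of Section~\ref{section-approx} we fix a model $\mathcal R$, with fraction field $\mathcal K$.
Set
$$A:=\mathcal R\otimes_RK\subseteq\mathcal K,\qquad A_L:=A\otimes_KL=\mathcal B\otimes_RK.$$
By~(iii) there is a homomorphism $\mathcal R\to\widehat R$.
It extends to a homomorphism of $K$-algebras
$$\st:A\to\mathbb A,$$
which we think of as taking the standard part at every finite place.

\begin{lemma}
\label{ring}
For every finite extension $L/K$:
\begin{itemize}
\item[(a)] $A_L$ is an integral domain and $\Pic(A_L)=0$;
\item[(b)] $A_L^\times/L^\times$ is torsion-free, and $A_L^\times=L^\times\cdot(\mathcal B^\times)^n$ for all $n\geq1$.
\end{itemize}
\end{lemma}

\begin{proof}
By~(i), $A_L$ is a domain.
By~(v), its finitely generated ideals are principal, since $m_B$ is invertible in it.
As $A_{L'}$ is a domain for every finite $L'/L$, the field $L$ is algebraically closed in $A_L$.
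So $A_L^\times/L^\times$ is torsion-free.
Finally, given $z\in A_L^\times$, choose $0\neq m\in R$ with $mz,mz^{-1}\in\mathcal B$, and apply~(vi) to the divisor $mz$ of $m^2$.
\end{proof}

The next lemma replaces the observation that a discrete compact set is finite.

\begin{lemma}
\label{bounded}
Suppose $L/K$ is finite and $f\in L[x_1,\dots,x_n]$ is nonconstant.
Suppose that its leading form has no nontrivial zero over $L_w$, for every place $w$ above $\infty$.
Then every zero of $f$ in $A_L^n$ lies in $L^n$.
\end{lemma}

\begin{proof}
Let $V$ be the set of $z\in\mathcal K$ such that $|z|\leq|t|^j$ for some integer $j$.
It is a valuation ring containing $K$.
By the last clause of~(iv), applied repeatedly, each $z\in V$ has a unique expansion $\lambda(z)=\sum_ic_it^i\in K_\infty$ with
$$\Big|z-\sum_{i>-j}c_it^i\Big|\leq|t|^{-j}\quad\text{for all }j.$$
The map $\lambda:V\to K_\infty$ is a homomorphism of $K$-algebras, and $\lambda(1/z)=0$ if $z\notin V$.
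If $z\in\mathcal R\cap V$, then subtracting the polynomial part of $\lambda(z)$ leaves an element of $\mathbb F_p$, by~(iv).
So $\mathcal R\cap V=R$ and $A\cap V=K$.

Now let $y\in A_L^n$ be a zero of $f$.
Expand its entries in a basis of $L/K$, and let $z\in A$ be a coefficient for which $|z|$ is greatest.
If $z\in V$ then all the coefficients lie in $A\cap V=K$, as desired.
Otherwise, divide the equation $f(y)=0$ by $z^{\deg f}$ and apply
$$\lambda\otimes1:V\otimes_KL\to K_\infty\otimes_KL=\prod_{w|\infty}L_w.$$
We find that the image of $y/z$ is a zero of the leading form.
It is nonzero, as one of its coefficients is $1$.
So it is nonzero over some $L_w$, a contradiction.
\end{proof}

\bigskip
\section{Approximation on torsors}
\label{section-approx}

\noindent
Our aim in this section is to show that all torsors have the following property.

\begin{definition}[Approximable]
An affine $K$-scheme $X$ of finite type is {\em approximable} if, for every $x\in X(A)$, the point $\st(x)$ lies in the closure of $X(K)$ in $X(\mathbb A)$.
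\end{definition}

To prove that $X$ is approximable it is enough to find, for each $x\in X(A)$, an approximable $X'$ and a morphism $X'\to X$ such that $x$ lifts to $X'(A)$.
We begin with three ways of changing the group.

\begin{lemma}
\label{smooth}
If all torsors under $H^\circ$ are approximable, then so are all torsors under $H$.
\end{lemma}

\begin{proof}
Let $X$ be an $H$-torsor and $x\in X(A)$.
The coordinate ring of the schematic image $Y$ of $x$ embeds in $A$, so $Y$ is geometrically integral by Lemma~\ref{ring}(a).
In particular $Y(K_s)$ is dense in $Y$.
Hence $Y$ lies in the closure of $X(K_s)$.
Over $K_s$ this closure is a translate of the closure of $H(K_s)$, and so is a disjoint union of $H^\circ$-torsors.
One of them contains $Y_{K_s}$.
That one is Galois-stable, and so it descends to an $H^\circ$-torsor over $K$ containing $x$.
\end{proof}

\begin{lemma}
\label{flexible}
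Suppose $X$ is an $H$-torsor and $N$ is a flexible normal subgroup of $H$.
If the $H/N$-torsor $X/N$ is approximable, then so is $X$.
\end{lemma}

\begin{proof}
The map $\pi:X\to X/N$ is smooth and surjective with geometrically connected fibres.
It is therefore open on adelic points \cite[Theorem~4.5]{adelic}.
Let $x\in X(A)$ and let $\Omega$ be an open neighbourhood of $\st(x)$.
Then $\pi(\Omega)$ is a neighbourhood of $\st(\pi x)$, so it contains a $K$-point $y$.
The fibre $X_y$ is an $N$-torsor, and $\Omega$ meets $X_y(\mathbb A)$.
By flexibility, $X_y\cong N$ and $\Omega$ meets $X_y(K)$.
\end{proof}

The third is a version for torsors of the familiar $z$-extensions of reductive groups.
For any group $H$, let $s(H)$ be the dimension of the quotient of $H^\circ_{\bar K}$ by its solvable radical.
On smooth connected groups $s$ is additive in extensions, and it does not increase on passing to a subgroup.

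\begin{lemma}
\label{cover}
Suppose $X$ is a torsor under a smooth connected group $H$.
Then there are a group $H_1$ of simply connected type with $s(H_1)=s(H)$, an $H_1$-torsor $X_1$, and a morphism $X_1\to X$ that is surjective on $A$-points.
\end{lemma}

\begin{proof}
Choose a finite extension $L/K$ such that $X(L)\neq\emptyset$, and such that the map from $H_{\bar K}$ onto the adjoint group of $H^{\red}$ descends to a homomorphism $H_L\to G$ with $G$ split.
Take a central extension
$$1\to Z\to G_1\to G\to1$$
in which $Z$ is a split torus and the derived group of $G_1$ is the simply connected cover $\widetilde G$ of $G$.
For instance, divide the product of $\widetilde G$ and a split maximal torus by the centre of $\widetilde G$.
A point of $X(L)$ identifies $X_L$ with $H_L$, and so gives an $H$-equivariant map $X\to\Res_{L/K}G$.
Put
$$H_1=H\times_{\Res_{L/K}G}\Res_{L/K}G_1,\qquad X_1=X\times_{\Res_{L/K}G}\Res_{L/K}G_1.$$
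Weil restriction preserves smooth surjections.
So $H_1$ is a central extension of $H$ by the smooth connected commutative group $E=\Res_{L/K}Z$, and $X_1$ is an $H_1$-torsor.
In particular $s(H_1)=s(H)$.
Since $\Pic(A_L)=0$, the map $G_1(A_L)\to G(A_L)$ is onto, and hence so is $X_1(A)\to X(A)$.

Let $\mathcal D$ be the derived group of $H_1^{\red}$.
The natural map $(H_1)_L\to G_1$ is surjective, and it induces an isogeny $\mathcal D\to\widetilde G_{\bar K}$.
Now $H^{\red}$ is the quotient of $H_1^{\red}$ by the image of $E$, which is central.
So $\mathcal D\to G_{\bar K}$ is a composite of central isogenies, and is central.
Then $\mathcal D\to\widetilde G_{\bar K}$ is central too, and is therefore an isomorphism.
\end{proof}

We turn to the solvable groups, starting with tori.

\begin{lemma}
\label{torus}
Torsors under tori are approximable.
\end{lemma}

\begin{proof}
Let $X$ be a torsor under a torus $T$, and let $x\in X(A)$.
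Choose a finite Galois extension $L/K$, with group $\Delta$, that splits $T$ and over which $X$ has a point $x_0$.
Let $\Lambda$ be the cocharacter lattice of $T_L$.
Write $x=x_0\tau$ with $\tau\in T(A_L)=\Lambda\otimes A_L^\times$.
As $x$ is fixed by $\Delta$, so is the class of $\tau$ in
$$Q:=T(A_L)/T(L)=\Lambda\otimes(A_L^\times/L^\times).$$

Fix $n\geq1$.
By Lemma~\ref{ring}(b), there is $z\in\Lambda\otimes\mathcal B^\times$ such that $\tau$ and $z^{n|\Delta|}$ have the same class in $Q$.
As $Q$ is torsion-free, the class of $z$ is also fixed by $\Delta$.
So if we let $\nu_n=\prod_{\delta\in\Delta}\delta(z)\in T(A)$, then $\nu_n^n$ has the same class as $\tau$.
It follows that
$$x_n:=x\nu_n^{-n}\in X(A)\cap X(L)=X(K).$$
We have $\st(x)=x_n\st(\nu_n)^n$.
All the $\st(\nu_n)$ lie in one profinite group, namely
$T(\mathbb A)\cap\big(\Lambda\otimes(\widehat R\otimes_RB)^\times\big)$.
So as $n$ runs through the factorials, $\st(\nu_n)^n\to1$ and $x_n\to\st(x)$.
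\end{proof}

\begin{lemma}
\label{woundpoints}
Suppose $f$ is as in Fact~\ref{wound}(c) and $Y$ is a torsor under $\ker f$.
Then $Y(A)=Y(K)$.
\end{lemma}

\begin{proof}
As $H^1(K,\Ga^n)=0$, the torsor $Y$ is defined by an equation $f(x)=a$ with $a\in K$.
Let $x\in A^n$ be a solution and let $q=\max_jq_j$.
By axiom~(ii) we can write
$$x_j=\sum_{0\leq i<q/q_j}t^ix_{ji}^{q/q_j}\quad\text{with }x_{ji}\in A.$$
As a polynomial in the $x_{ji}$, the leading form of $f-a$ is $\sum_{j,i}c_jt^{iq_j}x_{ji}^q$.
It has no nontrivial zero over $K$, since one would give a nontrivial zero of $\sum_jc_jx_j^{q_j}$.
In other words, its coefficients are linearly independent over $K^q$.
They remain so over $K_\infty^q$, because $1,t,\dots,t^{q-1}$ is a basis both of $K/K^q$ and of $K_\infty/K_\infty^q$.
So Lemma~\ref{bounded} applies, and all the $x_{ji}$ are in $K$.
\end{proof}

\begin{proposition}
\label{solvable}
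If $H^\circ$ is solvable then all $H$-torsors are approximable.
\end{proposition}

\begin{proof}
We use induction on $\dim H^\circ$.
By Lemma~\ref{smooth} we may assume $H=H^\circ$.
Let $U=\rad_u(H)$.
If $U_{\rm sp}\neq1$ then Lemma~\ref{flexible} and induction apply, so assume that $U$ is wound.
The solvable pseudo-reductive group $H/U$ is commutative \cite[1.2.3]{cgp}.
Let $T$ be a maximal torus of $H$.
By Fact~\ref{wound}(b), the normal subgroup $TU$ is $T\times U$.
So $T$ is normal in $H$, hence central, and $H/T$ is unipotent.
By Lemma~\ref{torus} we may assume $H\neq T$.

We claim that $H/T$ is not split.
If it were, it would be an affine space, and so over $K_s$ the $T$-torsor $H\to H/T$ would have a section preserving the identity.
Maps from an affine space to a torus are constant.
So this section would be unique, hence defined over $K$, and it would be a homomorphism.
Then $H$ would be the product of $T$ and a nontrivial split unipotent group, although $U$ is wound.

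By Fact~\ref{wound}, therefore, $H$ has a nontrivial quotient $H/M$ of the form $\ker f$.
Let $X$ be an $H$-torsor and $x\in X(A)$.
By Lemma~\ref{woundpoints}, the image of $x$ in $X/M$ is a $K$-point.
The fibre over that point is an $M$-torsor containing $x$, and it is approximable by induction.
\end{proof}

\begin{theorem}
\label{approx}
Every torsor under an affine $K$-group scheme of finite type is approximable.
\end{theorem}

\begin{proof}
Let $X$ be an $H$-torsor.
We use induction on $s(H)$, the case $s(H)=0$ being Proposition~\ref{solvable}.
By Lemmas~\ref{smooth} and~\ref{cover} we may assume that $H$ is smooth, connected, and of simply connected type.
By Lemma~\ref{flexible} we may divide by $\rad_u(H)_{\rm sp}$, which does not change $H^{\red}$, and so assume that $\rad_u(H)$ is wound.
None of these steps changes $s(H)$.

By Corollary~\ref{perfectpart}, $H$ has a normal subgroup $N=\prod_i\Res_{L_i/K}G_i$, with each $G_i$ basic, such that $H/N$ is solvable.
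If every factor is flexible then we conclude by Lemma~\ref{flexible} and Proposition~\ref{solvable}.
So suppose that some $G=G_i$, over $L=L_i$, is as in Fact~\ref{arithmetic}(b).

The natural surjection $N_L\to G$ has smooth connected kernel \cite[A.5.9, A.5.11]{cgp}.
Over $\bar K$ this kernel is the preimage of a product of simple factors of $N^{\red}$, so it is normalised by the connected group $H$.
Hence $H_L$ acts on $G$.
By connectedness it acts through the adjoint group of $G$, onto which $N_L$ already maps.
Replacing $L$ by the extension in Fact~\ref{arithmetic}(b), we obtain a surjection
$$\varphi:H_L\to\Aut(D),$$
where $D\neq L$ is a central simple $L$-algebra whose reduced norm has no nontrivial zero over any $L_w$ with $w|\infty$.
The pushout of $X_L$ along $\varphi$ is an $\Aut(D)$-torsor $Y$.
It is the scheme of isomorphisms $D\to D'$ for some central simple $L$-algebra $D'$.

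We claim that $Y(A_L)=Y(L)$.
Let $\psi:D'\otimes_LA_L\to D\otimes_LA_L$ be the inverse of a point of $Y(A_L)$.
It preserves reduced norms.
So for each $e\in D'$, the element $\psi(e)$ is a zero of the polynomial $\Nrd_D(y)-\Nrd_{D'}(e)$.
By Lemma~\ref{bounded}, $\psi(e)\in D$.
Thus $\psi$ is defined over $L$, as claimed.

It follows that the map $X\to\Res_{L/K}Y$ takes any $x\in X(A)$ to a $K$-point.
The fibre over this point contains $x$, and it is a torsor under the kernel $M$ of $H\to\Res_{L/K}\Aut(D)$.
Since $M_L\subseteq\ker\varphi$, we have $s(M)\leq s(H)-\dim\Aut(D)<s(H)$.
So the fibre is approximable by induction.
\end{proof}

\bigskip
\section{Deciding orbits}
\label{section-decide}

\noindent
Let $F$ be a global function field of characteristic $p$, let $S$ be a nonempty finite set of places, and let $\mathcal O_S$ be the ring of $S$-integers.
By Riemann--Roch there is $t\in F$ whose set of poles is exactly $S$.
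Then $F$ is a finite extension of $K=\mathbb F_p(t)$, and $\mathcal O_S$ is the integral closure of $R$ in $F$.
We take $(F,S)$ to be given by the multiplication table of an $R$-basis of $\mathcal O_S$, which can be computed from the usual presentations~\cite{hess}.

\begin{theorem}
\label{main}
There is an algorithm that, given $(F,S)$ and polynomials $f_1,\dots,f_r\in F[x_1,\dots,x_n]$ defining either the empty scheme or a torsor under some affine $F$-group scheme of finite type, decides whether the $f_i$ have a common zero in $\mathcal O_S^n$, and finds one if so.
\end{theorem}

\begin{proof}
Expanding in the given basis replaces the scheme $X$ defined by the $f_i$ with $\Res_{F/K}X$, and points over $\mathcal O_S$ with points over $R$.
Weil restriction commutes with products, so $\Res_{F/K}X$ is again empty or a torsor.
We may thus assume that $\mathcal O_S=R$ and, clearing denominators, that the $f_i$ have coefficients in $R$.
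Let $\theta$ be the sentence saying that they have no common zero.

The algorithm runs through $R^n$ looking for a common zero, and at the same time through the formal proofs from $\mathsf T$ looking for a proof of $\theta$.
Since $R$ is a model of $\mathsf T$, whichever it finds gives the correct answer.

To see that it halts, suppose $\mathsf T$ does not prove $\theta$.
By G\"odel's completeness theorem, the $f_i$ have a common zero $x$ in some model $\mathcal R$ of $\mathsf T$.
Then $X$ is nonempty, and so is a torsor.
The point $\st(x)$ lies in the open subset $X(\mathbb A)\cap\widehat R^n$ of $X(\mathbb A)$.
By Theorem~\ref{approx}, this subset contains a point of $X(K)$.
As $K\cap\widehat R=R$, that point is in $R^n$.
\end{proof}

Suppose $G$ is a closed $F$-subgroup scheme of $\GL_n$.
For nonzero $m\in\mathcal O_S$, let $\Gamma(m)$ be the group of $\gamma\in G(F)\cap\GL_n(\mathcal O_S)$ with $\gamma\equiv1\bmod m$.
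By a {\em congruence group} we mean a subgroup $\Gamma\leq G(F)$ containing some $\Gamma(m)$ with finite index.
It is given by equations for $G$, the element $m$, and a list of coset representatives.

\begin{corollary}[The orbit problem]
\label{orbit}
There is an algorithm that, given $(F,S)$, a congruence group $\Gamma\leq G(F)$, an action of $G$ on an $F$-scheme $V$ of finite type, and $a,b\in V(F)$, decides whether $\gamma a=b$ for some $\gamma\in\Gamma$, and finds such a $\gamma$ if there is one.
\end{corollary}

\begin{proof}
Replacing $a$ by its translates under the coset representatives, we may assume $\Gamma=\Gamma(m)$.
The closed subscheme $\{g\in G:ga=b\}$ is empty or a torsor under the stabiliser of $a$.
Embed it in affine space by $g\mapsto\big((g-1)/m,\,g^{-1}\big)$.
Its integral points are then the $\gamma\in\Gamma(m)$ with $\gamma a=b$, and Theorem~\ref{main} applies.
\end{proof}

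Taking for $V$ a space of tuples of matrices, or of polynomials, we get:

\begin{corollary}
The conjugacy and simultaneous conjugacy problems are decidable in congruence groups over global function fields, and in particular in $\GL_n(\mathbb F_q[t])$ and $\GL_n(\mathbb F_q[t,t^{-1}])$ for all $n$ and $q$.
So are simultaneous similarity of matrices over $\mathcal O_S$, and $\GL_n(\mathcal O_S)$-equivalence of systems of forms of any degrees.
\end{corollary}

\begin{corollary}
Isomorphism is decidable for finitely generated $\mathcal O_S$-modules equipped with finitely many multilinear operations.
In particular it is decidable for module-finite $\mathcal O_S$-algebras, associative or not, and for finitely generated modules over a module-finite associative $\mathcal O_S$-algebra.
\end{corollary}

\begin{proof}
Regarding multiplication by the basis elements of $\mathcal O_S$ as further operations, we may assume $\mathcal O_S=R$.
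We may also assume that the two modules have the same rank.
Write them as $M=R^n\oplus M_0$ and $M'=R^n\oplus M_0'$, where $M_0$ and $M_0'$ are finite and killed by some $m\neq0$.
A module isomorphism has the form $(v,w)\mapsto(\gamma v,\beta v+\delta w)$, where $\gamma\in\GL_n(R)$, $\beta:R^n\to M_0'$ is linear, and $\delta:M_0\to M_0'$ is an isomorphism.

Compatibility with the operations is a finite list of equations in $M'$.
Their components in $R^n$ say that $\gamma$ is an isomorphism between the structures $M\otimes K$ and $M'\otimes K$.
Their components in $M_0'$ depend only on $\beta$, $\delta$ and the residue of $\gamma$ modulo $m$, for which there are finitely many possibilities.
So we have to decide, for finitely many matrices $\gamma_0$, whether the scheme of isomorphisms $M\otimes K\to M'\otimes K$ has a point in $\GL_n(R)$ congruent to $\gamma_0$ modulo $m$.
This scheme is empty or a torsor.
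Embed it by $g\mapsto\big((g-\gamma_0)/m,\,g^{-1}\big)$ and apply Theorem~\ref{main}.
\end{proof}

\begin{remark}
In~\cite{gs1} an arithmetic group may be any finite index subgroup of $G(\mathbb Z)$, specified by a bound on its index and a membership test.
With that form of input the orbit problem is undecidable in characteristic $p$.
Indeed, let $G=\Ga^2$ act on the line by $(x,y)\cdot z=z+y$.
Given a Turing machine, let $\ell:R\to\mathbb F_p$ be the linear map that takes $t^j$ to $1$ if the machine halts at step $j$, and to $0$ otherwise.
Then $\Gamma=\{(x,y)\in R^2:\ell(x)=y(0)\}$ has index $p$ in $G(R)$, and membership in it is decidable uniformly in the machine.
But $1$ is in the $\Gamma$-orbit of $0$ if and only if the machine halts.
\end{remark}

\bigskip
\begin{thebibliography}{99}

\bibitem{bt}
F.~Bruhat and J.~Tits, Groupes alg\'ebriques sur un corps local. Chapitre III, {\em J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 34 (1987), 671--698.

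\bibitem{conrad}
B.~Conrad, Finiteness theorems for algebraic groups over function fields, {\em Compos. Math.} 148 (2012), 555--639.

\bibitem{adelic}
B.~Conrad, Weil and Grothendieck approaches to adelic points, {\em Enseign. Math.} 58 (2012), 61--97.

\bibitem{cgp}
B.~Conrad, O.~Gabber and G.~Prasad, {\em Pseudo-reductive groups}, second edition, Cambridge University Press, 2015.

\bibitem{dh}
C.~Demarche and D.~Harari, Local-global principles for homogeneous spaces of reductive groups over global function fields, arXiv:2107.08906.

\bibitem{denef}
J.~Denef, The Diophantine problem for polynomial rings of positive characteristic, in {\em Logic Colloquium '78}, North-Holland, 1979, 131--145.

\bibitem{donlagic}
A.~\DJ onlagi\'c, Brauer--Manin obstructions for homogeneous spaces of commutative affine algebraic groups over global fields, arXiv:2410.12127.

\bibitem{grunewald}
F.~Grunewald, Solution of the conjugacy problem in certain arithmetic groups, in {\em Word Problems II}, North-Holland, 1980, 101--139.

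\bibitem{gi}
F.~Grunewald and N.~Iyudu, The conjugacy problem for two by two matrices over polynomial rings, arXiv:0801.3011.

\bibitem{gs1}
F.~Grunewald and D.~Segal, Some general algorithms. I: Arithmetic groups, {\em Ann. of Math.} 112 (1980), 531--583.

\bibitem{gs2}
F.~Grunewald and D.~Segal, Decision problems concerning $S$-arithmetic groups, {\em J. Symbolic Logic} 50 (1985), 743--772.

\bibitem{harder}
G.~Harder, \"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen. III, {\em J. Reine Angew. Math.} 274/275 (1975), 125--138.

\bibitem{hess}
F.~Hess, Computing Riemann--Roch spaces in algebraic function fields and related topics, {\em J. Symbolic Comput.} 33 (2002), 425--445.

\bibitem{margulis}
G.~A.~Margulis, Cobounded subgroups of algebraic groups over local fields, {\em Funct. Anal. Appl.} 11 (1977), 119--128.

\bibitem{matsumoto}
H.~Matsumoto, Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es, {\em Ann. Sci. \'Ecole Norm. Sup.} 2 (1969), 1--62.

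\bibitem{nagao}
H.~Nagao, On $\GL(2,K[x])$, {\em J. Inst. Polytech. Osaka City Univ. Ser. A} 10 (1959), 117--121.

\bibitem{prasad}
G.~Prasad, Strong approximation for semi-simple groups over function fields, {\em Ann. of Math.} 105 (1977), 553--572.

\bibitem{rr}
A.~Robinson and P.~Roquette, On the finiteness theorem of Siegel and Mahler concerning diophantine equations, {\em J. Number Theory} 7 (1975), 121--176.

\bibitem{rosengarten}
Z.~Rosengarten, Tamagawa numbers and other invariants of pseudo-reductive groups over global function fields, arXiv:1806.10723.

\bibitem{sarkisyan}
R.~A.~Sarkisyan, The conjugacy problem for collections of integral matrices, {\em Mat. Zametki} 25 (1979), 811--824.

\bibitem{steinberg}
R.~Steinberg, {\em Lectures on Chevalley groups}, University Lecture Series 66, American Mathematical Society, 2016.

\end{thebibliography}

\end{document}
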